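\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\cs}{\mathsf s}
\newcommand{\cu}{\mathsf u}
\newcommand{\ta}{\mathtt a}
\newcommand{\tb}{\mathtt b}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\DeclareMathOperator{\Ext}{Ext}

\title[Global spectral rigidity of surfaces]{Global spectral rigidity of negatively curved surfaces with simple length spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that two closed oriented negatively curved surfaces with simple length spectra are isometric if they have the same Laplace spectrum. The metrics are $C^\infty$. They need not be close, analytic or symmetric, and no lower bound on the gaps between lengths is assumed.

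This follows from a theorem about every negatively curved surface of nonconstant curvature: the unmarked set of Birkhoff normal forms of its closed geodesics determines it up to a common finite Riemannian cover. The main step shows that some finite combination of normal form coefficients is minimized by finitely many closed geodesics.
\end{abstract}
\maketitle

\section{Introduction}

Croke \cite{Cr} and Otal \cite{Ot} showed that a negatively curved surface is determined by the lengths of its closed geodesics, provided each length is labelled by its homotopy class. The Laplace spectrum gives the lengths without the labels, and it does not always determine the surface \cite{Vi,Su}. In these examples, however, different geodesics share a length. The labels were recently recovered for \emph{nearby} systems with \emph{exponentially separated} lengths, by Drach and Kaloshin \cite{DK} for expanding circle maps and by DeWitt, Durham, Marshall Reber and O'Hare \cite{DDRO} for negatively curved metrics. Here we prove a global theorem for surfaces in which different geodesics are only required to have different lengths.

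\subsection{Setup and main results}

A \emph{surface} is a closed, connected, oriented $C^\infty$ Riemannian surface of negative curvature. Closed geodesics may be iterated. The length spectrum is \emph{simple} if distinct unoriented closed geodesics have distinct lengths.

\begin{mainthm}[Spectral rigidity]\label{A}
Two surfaces with simple length spectra and the same Laplace spectrum are isometric.
\end{mainthm}

To a closed geodesic $\gamma$ we attach the formal series
\[
B(\gamma)=B_0(\gamma)+B_1(\gamma)I+B_2(\gamma)I^2+\cdots .
\]
Here $B_0(\gamma)=\ell(\gamma)$ is the length, $B_1(\gamma)>0$, and the Birkhoff normal form of the Poincar\'e map is $(x,y)\mapsto(e^{B'(xy)}x,e^{-B'(xy)}y)$. The \emph{Birkhoff spectrum} $\mathcal B(M)$ is the set of all these series, with no marking and no multiplicities.

\begin{mainthm}[Rigidity of the Birkhoff spectrum]\label{B}
If $\mathcal B(M_1)=\mathcal B(M_2)$ and $M_1$ has nonconstant curvature, then $M_1$ and $M_2$ have a common finite Riemannian cover. In particular, only finitely many surfaces of a given genus have the Birkhoff spectrum of $M_1$.
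\end{mainthm}

Sunada's examples show that the covers are necessary. The role that sparsity plays in \cite{DK,DDRO} is taken over by the following result.

\begin{mainthm}[Finitely many minimizers]\label{C}
For every surface of nonconstant curvature there are a finite combination $F=\sum c_kB_k$ and $\eps>0$ with the following property. The function $F$ vanishes on a nonempty finite set of closed geodesics and their iterates, and $F\ge\eps$ on all other closed geodesics.
\end{mainthm}

\begin{remark}[Scope]
Theorem~\ref{A} assumes simplicity for both surfaces, and it uses more of the Laplace spectrum than the lengths. It does not settle Sarnak's finiteness conjecture \cite{Sa} when lengths are repeated. Simplicity is a residual condition, whereas exponential separation fails for a residual set of metrics \cite{DJ}.
\end{remark}

\subsection{Some history of the question}

Guillemin and Kazhdan \cite{GK} excluded isospectral deformations of negatively curved surfaces. Isospectral sets of surfaces are compact \cite{OPS}, and a generic hyperbolic surface is spectrally determined \cite{Wo}. The local theorems of \cite{DK,DDRO} are complemented by the prevalence of exponential separation \cite{DK2} and by Humbert's local length spectrum rigidity of hyperbolic surfaces \cite{Hu}.

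Guillemin \cite{Gu} and Zelditch \cite{Ze} proved that Birkhoff normal forms are spectral invariants; see also \cite{ISZ}. Each normal form describes the flow only near one orbit. Theorem~\ref{B} assembles them.

Several of our tools have precedents. Expansions along orbits that shadow homoclinic orbits are used for marked problems in \cite{DKL,Os}, and such orbits resemble the messengers of \cite{DK}. Nonstationary normal forms appear in \cite{HK,DL}, and the function $h$ of Section~\ref{S7} is a version of the Zygmund function studied by Hurder and Katok \cite{HK}. Periodic minimizers for \emph{generic} observables are due to Contreras \cite{Co}, and Gao and Shen \cite{GS} derive low complexity of minimizers from transversality. The combinatorics of extension graphs comes from \cite{Ca,Be}. The products in Section~\ref{long} are modelled on Bonahon's shears \cite{Bo}.

\subsection{Strategy of the proof}

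\begin{enumerate}
\item \emph{Switch two orbits.} Suppose two orbits stay close for a time $T$, and exchange their futures. Then $B_k$ changes by about $T^k$ times an exponentially small signed area. Hence the minimizing set of a combination of the $B_k$ is monotone and has linear complexity.
\item \emph{Minimize the complexity.} Choose a combination whose minimizing set is as simple as possible. If this set were infinite, rewarding one kind of switch would give a second set that is equally simple. Comparing the two gives a contradiction.
\item \emph{Match passages.} A geodesic on which $F$ is bounded consists of a few long passages near the minimizers. Equal normal forms force these passages to match. This identifies an arc of an unstable leaf of $M_1$ with an arc for $M_2$.
\item \emph{Magnify the arc.} We obtain a $C^1$ map of the boundary circles that conjugates subgroups of finite index. The theorem of Croke and Otal then applies.
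\end{enumerate}

\subsection{The structure of the paper}

Sections~\ref{S2} and~\ref{S3} are preliminary. Section~\ref{S4} expands the normal form of an orbit with long passages. Section~\ref{S5} carries out steps (1) and (2), and Sections~\ref{S6} and~\ref{S7} carry out steps (3) and (4). The main theorems are deduced in Section~\ref{S8}. Statements about sequences are understood after passing to subsequences.

\section{Preliminaries from analysis}\label{S2}

\subsection{Contact Hamiltonians}

A function $h(x,y)$ defines the vector field $h_y\partial_x-h_x\partial_y+(yh_y-h)\partial_\tau$, which preserves $d\tau-y\,dx$. We write $\exp h$ for its time-one map and keep $e^{(\cdot)}$ for the scalar exponential. The Lie bracket is $[f,h]=f_xh_y-f_yh_x$. Put $I=xy$, let a prime on a series denote $d/dI$, and give $x^iy^j$ the \emph{weight} $j-i$. If $H=H(I)$ and $h$ has weight $k$, then
\begin{equation}\label{Ad}
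\exp H\,\exp h\,\exp(-H)=\exp(e^{kH'}h),\qquad [y\,p(I),x\,r(I)]=-(Ipr)'.
\end{equation}

Estimates of series and maps refer to each Taylor coefficient at $x=y=0$. Constants may depend on the coefficient, but exponential rates may not. Suppose some maps are bounded in $C^\infty$ and move the axis by $O(\eps)$. By Taylor's formula, each coefficient of their composition is, up to $O(\eps^N)$, a polynomial in finitely many of their coefficients. So modulo $O(\eps^N)$ we may compute with formal series and the Campbell--Hausdorff formula. In particular, a map $\mathrm{id}+O(\eps)$ preserving the contact form factors as
\begin{equation}\label{Gauss}
\exp h_-\,\exp h_0\,\exp h_+ ,
\end{equation}
with factors of negative, zero and positive weights. The factors are unique modulo $O(\eps^N)$. The same holds for any other order of the factors.

\subsection{Independence of exponentials}

Let $|F|_N$ be the largest modulus of the coefficients of a series $F$ up to order $N$.

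\begin{lemma}\label{indep}
Let $V\subset\R[[\zeta]]$ be finite dimensional. Consider a sequence of sums $F=\sum_{i=1}^kp_ie^{-E_i\zeta}$ with $k$ fixed, $p_i\in V$, $E_i=O(T)$ and $T\to\infty$. Put $i,j$ in the same \emph{cluster} if $E_i-E_j$ is bounded. There is $N$ such that every coefficient of the sum over a cluster is $O(T^C|F|_N)$, with $C$ depending on the coefficient.
\end{lemma}

\begin{proof}
Multiplication by $e^{E_1\zeta}$ costs only powers of $T$, so assume $E_1=0$. Put $S=1+\max|E_i|$. Call a sequence of series $G$ \emph{controlled} if, for some $d$, each of its coefficients is $O(|G|_d)$. We prove the lemma, and also that $F(z/S)$ is controlled, by induction on the number of clusters.

The coefficients of $F$ are linear forms in $(p_i)$ that depend polynomially on $(E_i)$. By Hilbert's basis theorem, all are polynomial combinations of finitely many of them. This settles the case of one cluster.

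Otherwise $S\to\infty$. Group the terms by the limit $\lambda$ of $E_i/S$; there are at least two groups. Write the sum over a group as $e^{-E\zeta}G(\zeta)$, where $E$ is one of its exponents. By induction $G(z/S')$ is controlled for some $S'=o(S)$. Hence, unless $G=0$, the series $G(z/S)/|G(z/S)|_d$ converges to a nonzero polynomial.

Divide $F(z/S)$ by the largest of the numbers $|G(z/S)|_d$. The limit is $\sum_\lambda P_\lambda(z)e^{-\lambda z}$ with polynomials $P_\lambda$ not all zero, so it is nonzero. Thus $F(z/S)$ is controlled, and $|G(z/S)|_d=O(|F(z/S)|_{d'})$ for some $d'$. Now apply the induction hypothesis to each $G$.
\end{proof}

\section{Preliminaries on geodesic flows}\label{S3}

\subsection{Normal charts}

Let $\ph_t$ be the geodesic flow of a surface $M$.

\begin{lemma}\label{charts}
There are $\theta>0$, Darboux charts $\psi_z$ centred at the points $z\in SM$, and series $b(z)=1+b_1(z)I+b_2(z)I^2+\cdots$ such that, for bounded $t$,
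\[
\psi_{\ph_tz}^{-1}\psi_z=\exp\int_0^tb(\ph_sz)\,ds
\]
up to an error that is flat along the axis. All derivatives of $\psi_z$ and all $b_k$ are $\theta$-H\"older in $z$. In particular $B(\gamma)=\int_\gamma b$.
\end{lemma}

\begin{proof}
The bundles $E^u,E^s$ are orientable. Start with Darboux charts whose $x$- and $y$-axes are tangent to them. The transitions are generated by Hamiltonians $1+b_1(z)xy+O(|x|^3+|y|^3)$.

We remove the monomials of weight $k\ne0$, degree by degree, by changes of chart $\exp(a(z)x^iy^j)$. Each requires solving $\dot a-kb_1a=f$ along the flow. Integration over the past or the future gives a bounded solution. If $\theta$ is small in terms of the hyperbolicity constants, then $f\in C^\theta$ implies $a\in C^\theta$ for every $k\neq0$. Borel's lemma realizes the resulting formal charts.
\end{proof}

Composing $\psi_z$ with the exponential of a series in $I$ changes $b$ by a coboundary.

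The same proof in discrete time gives a stability statement. Suppose a closed, uniformly hyperbolic chain of $n$ uniformly smooth charts has transitions $\exp H_i(I)+O(\eps)$, with $H_i$ bounded. Then the closed orbit shadowing it has
\begin{equation}\label{stable}
B(\gamma)=\sum H_i+O(n\eps).
\end{equation}
Indeed, recentring, turning the axes and each later step move the charts by $O(\eps)$.

\subsection{Asymptotic orbits}

We write $z_t=\ph_tz$, and $h^{(k)}$ for the part of $h$ of weight $k$.

\begin{lemma}\label{asym}
For $\tilde z\in W^{ss}(z)$ there is a formal Hamiltonian $h$ with negative weights such that, for every $N$, as $t\to+\infty$,
\[
\psi_{\tilde z_t}^{-1}\psi_{z_t}=\exp\Big(\int_t^\infty\big(b(z_s)-b(\tilde z_s)\big)ds\Big)\exp\Big(\sum_{k<0}e^{k\int_0^tb'(z_s)ds}h^{(k)}\Big)+O(e^{-Nt}).
\]
For pairs at bounded distance in the leaf, the error is uniform and $h$ depends continuously on the pair. The same holds for $W^{uu}$ as $t\to-\infty$, with positive weights and with $\int_{-\infty}^t(b(\tilde z_s)-b(z_s))ds$ in the first factor.
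\end{lemma}

\begin{proof}
The left side is $\mathrm{id}+O(e^{-ct})$. Factor it as $\exp h_0\exp h_-\exp h_+$, and pass from $t$ to $t+1$ using Lemma~\ref{charts} and \eqref{Ad}. Up to $O(e^{-Nt})$, this adds $\int_t^{t+1}(b(\tilde z_s)-b(z_s))ds$ to $h_0$. It multiplies the part of weight $k\ne0$ by $e^{k\int_t^{t+1}b'(z_s)ds}$.

All parts tend to zero. This determines $h_0$ and forces $h_+=O(e^{-Nt})$. For $k<0$, the part of weight $k$ divided by $e^{k\int_0^tb'}$ converges faster than any exponential. Its limit is $h^{(k)}$.
\end{proof}

Write $h^{(-1)}=x\,\cs(z,\tilde z)$ in the stable case and $h^{(1)}=-y\,\cu(z,\tilde z)$ in the unstable case. Thus $\cs,\cu\in\R[[I]]$. Their constant terms are limits of rescaled displacements, so they are the usual affine parameters of the leaves. Composing transitions gives
\begin{equation}\label{add}
\begin{aligned}
\cu(z_t,\tilde z_t)&=e^{\int_0^tb'(z_s)ds}\,\cu(z,\tilde z),\\
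\cu(z,\hat z)&=\cu(z,\tilde z)+e^{\int_{-\infty}^0(b'(z_s)-b'(\tilde z_s))ds}\,\cu(\tilde z,\hat z),
\end{aligned}
\end{equation}
and likewise for $\cs$.

\subsection{Switching at an encounter}

Two orbits $z,\tilde z$ have an \emph{encounter} of duration $T$ if they stay within a small fixed distance for $0\le t\le T$. Let $z^1$ have the past of $z$ and the future of $\tilde z$, and let $z^2$ have the past of $\tilde z$ and the future of $z$. To \emph{switch} is to replace $z,\tilde z$ by $z^1,z^2$.

For H\"older $f$, let $\Delta f$ be the resulting change of $\int f$. It is defined as a limit over long segments with asymptotically equal endpoints, and it vanishes on coboundaries. Sliding $\tilde z$ along its orbit if necessary, put
\[
q=\cs(z^1,\tilde z)\;\cu(z_T,z^1_T)\;e^{-\int_0^Tb'(z_t)dt}.
\]

\begin{lemma}\label{twist}
$\Delta b=(Iq)'+O\big(e^{-cT}e^{-\int_0^Tb_1}\big)$.
\end{lemma}

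\begin{proof}
Let $g$ be the transition from the chart of $z$ to that of $\tilde z$ at time $T/2$. Passing through $z^1$, Lemma~\ref{asym} writes $g$ in the form \eqref{Gauss}. Here $h_0$ is the excess of $\int b$ along $z^1$ over the corresponding halves of $z$ and $\tilde z$. Passing through $z^2$ does the same for $g^{-1}$, with a middle term $\tilde h_0$. So $\Delta b=h_0+\tilde h_0$.

On the other hand, reordering $g^{-1}=\exp(-h_+)\exp(-h_0)\exp(-h_-)$ gives
\[
h_0+\tilde h_0=[h_+^{(1)},h_-^{(-1)}]+\cdots .
\]
Each omitted term contains both $h_+$ and $h_-$, together with a further exponentially small factor or a higher weight. Now use \eqref{Ad}.
\end{proof}

An encounter is \emph{proper} if the constant terms of the above $\cs$ and $\cu$ are bounded away from zero.

\subsection{Results that we quote}

\begin{itemize}
\item[(R1)] If the length spectrum is simple, the Laplace spectrum determines the length and the Birkhoff normal form of every closed geodesic \cite[Corollary II.1]{Ze}, \cite{ISZ}. (The two orientations contribute equally to the wave trace.)
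\item[(R2)] If $B_2(\gamma)=0$ for all $\gamma$, that is, if the Anosov cocycle is trivial, then the curvature is constant \cite{HK,Gh}.
\item[(R3)] Surfaces with the same marked length spectrum are isometric \cite{Cr,Ot}.
\item[(R4)] The bundles $E^u,E^s$ and the weak foliations of a surface are $C^1$ \cite{HP}.
\item[(R5)] If a transitive $C^1$ Anosov flow is not a suspension, then each strong unstable leaf is dense \cite{Pl}.
\item[(R6)] A hyperbolic surface never has simple length spectrum \cite{Ra}. In nonconstant curvature, the isometry group of the universal cover is discrete \cite{Eb}.
\end{itemize}

\section{Orbits with long passages}\label{S4}

Suppose $b$ equals a constant series $\beta=\sum\beta_kI^k$ on a compact invariant set $K$, with $\beta_2\ne0$. Then $\zeta=\beta'(I)-\beta_1$ is a formal coordinate. Fix a finite list of formal Hamiltonians, each having only negative or only positive weights. For $h$ in the list, call
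\[
\exp\sum_ke^{-|k|t\beta'}h^{(k)}
\]
a \emph{stable} or \emph{unstable shear of age $t$}, respectively. By Lemma~\ref{asym}, transitions between asymptotic orbits of $K$ have this form.

Fix $\Lambda>0$, let $T\to\infty$, and call a quantity \emph{negligible} if it is $O(T^Ce^{-\Lambda T})$. A sequence of closed orbits is \emph{tame} if each shadows a closed pseudo-orbit of length $\asymp T$ with boundedly many jumps, as follows.
\begin{enumerate}
\item[(a)] The $j$th jump is at the midpoint of a time interval $[t_j^-,t_j^+]$ of length $T_j\ge T$, called a \emph{passage}. Moreover $t_{j+1}^\pm-t_j^\pm\to\infty$.
\item[(b)] The transition along the segment from jump $j$ to jump $j+1$ is $\exp(t_j\beta+H_j)$. Here $t_j$ is the elapsed time up to $O(1)$, and $H_j$ lies in a fixed finite set of series.
\item[(c)] Up to a negligible error, the transition at jump $j$ is a product of boundedly many shears. Two \emph{principal} shears have age $T_j/2+O(1)$: a stable one, applied first, and an unstable one. The other ages exceed $T_j/2$ by amounts tending to infinity.
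\end{enumerate}
Let $(Iq_j)'$ be the bracket of the weight $1$ and weight $-1$ parts of the principal shears. Put $A_j=\lim q_j(0)e^{\beta_1T}$.

\begin{prop}\label{expand}
For a tame sequence, up to a negligible error,
\[
B(\gamma)=\sum_j(t_j\beta+H_j)+\sum_ip_i(I)e^{-E_i\beta'(I)} .
\]
There are boundedly many terms, $T-O(1)\le E_i\le O(T)$, and the $p_i$ lie in a fixed finite-dimensional space. Moreover:
\begin{enumerate}
\item[(i)] For $1\le m<\Lambda/\beta_1$, the terms with $E_i=mT+O(1)$ have at $I=0$ the total value
\[
\frac{m^{m-2}}{m!}(2\beta_2T)^{m-1}e^{-m\beta_1T}\Big(\sum_jA_j^m+o(1)\Big).
\]
\item[(ii)] Suppose $\Lambda\ge3\beta_1$, the passages are disjoint, all shears are principal, and $T_j/T\to1$. Then the terms with $E_i\le5T/2$ are of three kinds: the series $(Iq_j)'$; terms with $E_i=2T_j+O(1)$; and, for each $j$, the bracket of the weight $1$ part at jump $j+1$ with the weight $-1$ part of jump $j$ transported there.
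\end{enumerate}
\end{prop}

\begin{proof}
Factor every jump as in \eqref{Gauss}. Move each $\exp h_-$ to the next jump by \eqref{Ad} and factor again. Then move each $\exp h_+$ to the previous jump and factor again. Repeat. Each move is a change of size $O(e^{-cT})$ of the charts along the pseudo-orbit.

All terms produced are Lie monomials in the homogeneous parts of the shears. A monomial of nonzero weight that remains after many rounds either has many factors or contains a piece carried many times around the orbit. So after boundedly many rounds only weight zero remains, up to negligible terms, and \eqref{stable} applies.

Consider a monomial at jump $j$. Let $k$ be its weight, and let $|k|+2m$ be the sum of the absolute weights of its factors. It has the form $p\,e^{-E\beta'}$, where $p$ is a polynomial with fixed coefficients in the ages and the $t_j$. We claim that
\begin{equation}\label{exponent}
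E\ge|k|T_j/2+mT-O(1).
\end{equation}
This holds for the parts of a shear. Brackets preserve it because $T_j\ge T$. A move to a neighbouring jump preserves it with a gain of $|k|$ times a difference $t^\pm_{j+1}-t_j^\pm$. This proves the first assertion.

In case (ii), each gain is at least $T-O(1)$. So a monomial of weight zero with $E\le5T/2$ either involves no move and has $m\le2$, or involves one move and has $m=1$. This proves (ii).

For (i), give $x,y$ degree $1$, and give ages and times degree $-2$. A part of weight $k$ has degree at least $|k|$, and a bracket lowers the degree by $2$. A monomial of weight zero has at most $2m$ factors, so $p(0)=O(T^{m-1})$. Order $T^{m-1}$ is reached only by using the linear terms of the Hamiltonians and replacing $\beta'$ by $\beta_1+2\beta_2I$.

By \eqref{exponent}, the terms of this order with $E=mT+O(1)$ involve only the principal shears of a single jump. So it suffices to compute $h_0(0)$ in \eqref{Gauss} for
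\[
D^{-1}\exp(\mu y)\,D^2\exp(\lambda x)\,D^{-1},\qquad D^2=\exp T(\beta_1I+\beta_2I^2).
\]
The map $\exp h_+$ preserves the $x$-axis, and $\exp h_-$ preserves the plane $x=0$ and the function $\tau$ on it. Hence the point of the $x$-axis that is mapped into $\{x=0\}$ arrives at height $-h_0(0)$.

Put $\kappa=2\beta_2T$ and $q=-\lambda\mu e^{-\beta_1T}$. Following that point gives $h_0(0)=J-\kappa J^2/2$, where $J=qe^{\kappa J}$. Thus $q\,dh_0(0)/dq=J$, and Lagrange inversion gives
\[
h_0(0)=\sum_{m\ge1}\frac{m^{m-2}}{m!}\kappa^{m-1}q^m.\qedhere
\]
\end{proof}

Lemma~\ref{indep}, in the variable $\zeta$, now gives the following.

\begin{cor}\label{cancel}
Let $\gamma,\tilde\gamma$ be tame for the same $T$, and let $\lambda,\tilde\lambda$ be convergent sequences of numbers. Suppose $\lambda B(\gamma)-\tilde\lambda B(\tilde\gamma)$ is negligible modulo $\R\beta$. Then each cluster of the exponents $E_i$ contributes a negligible amount to it. In particular,
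\[
\lim\lambda\sum_jA_j^m=\lim\tilde\lambda\sum_j\tilde A_j^m\qquad(1\le m<\Lambda/\beta_1).
\]
\end{cor}

\section{A combination with finitely many minimizers}\label{S5}

Let $M_1,M_2$ be as in Theorem~\ref{B}, and let $X=SM_1\sqcup SM_2$.

\subsection{Costs}

Let $f$ be a finite combination of the $b_k$. The infimum $m(f)$ of its averages over closed orbits is the same on both components. There is a function $v$ with $\|v\|_{C^\theta}\le C\|f\|_{C^\theta}$ for which every orbit segment has nonnegative \emph{cost}
\[
\int_0^t\big(f(z_s)-m(f)\big)ds+v(z)-v(z_t).
\]
This is the Ma\~n\'e lemma; compare \cite{LT}. To get the norm bound, charge a broken orbit $\int(f-m(f))$ plus $C\|f\|_{C^\theta}d^\theta$ for each jump of size $d$. For large $C$, shadowing shows that closed broken orbits have nonnegative charge. Let $v(z)$ be the infimum of the charges of broken orbits ending at $z$.

A switch changes the total cost by $\Delta(f-m(f))$. Since costs are nonnegative, for every $D>0$
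\begin{equation}\label{switch}
\Delta(f-m(f))\ge-\big(\text{cost of $z$ and $\tilde z$ on $[-D,T+D]$}\big)-C\|f\|_{C^\theta}e^{-cD}.
\end{equation}
The \emph{Aubry set} $K(f)$ consists of the limits of points on closed orbits whose costs tend to zero. Its orbits have zero cost for every choice of $v$. The goal of this section is the following.

\begin{prop}\label{finite}
For some $f$, the set $K(f)$ is a finite union of closed orbits and meets both components. After a change of charts, $b$ equals a constant $\beta$ on $K(f)$, and $\beta_2\ne0$.
\end{prop}

By (R2) there is a sign $\varsigma$ with $\varsigma B_2(\gamma)>0$ for some $\gamma$. For a segment of duration $T$ put $\Theta=\varsigma\int b_2$. For a polynomial $P=\sum p_k\Theta^k$ put
\[
f_P=\sum p_kf_k,\qquad f_k=\frac{k!\,b_k}{(k+1)(-2\varsigma)^k},\qquad K(P)=K(f_P).
\]
By Lemma~\ref{twist}, a long proper encounter with $\Theta\ge cT$ has
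\begin{equation}\label{poly}
\Delta f_k=q(0)\big(\Theta^k+O(\Theta^{k-1})\big).
\end{equation}
Let $P_0=-\varsigma\Theta^2$. Then $m(f_{P_0})<0$, so $\Theta\ge cT-C$ on orbits of zero cost for $P_0$, and on all orbits that stay near them.

\subsection{Coding}

Let $Z$ be a compact invariant set containing neither component of $X$. Weak stable leaves of points with dense forward orbit are dense and miss $Z$, and similarly for unstable leaves. So $Z$ has a cross-section made of finitely many small disjoint rectangles whose sides lie in such leaves.

Cut the rectangles along such leaves into cells. Make the cells so small that the forward and backward return maps are continuous on each cell meeting $Z$. Itineraries then identify $Z$, and every compact invariant set near it, with a suspension of a subshift. The words of that subshift are called \emph{legal}.

The \emph{extension graph} $\Ext(W)$ of a legal word $W$ is bipartite. Its vertices are the letters that can precede $W$ and the letters that can follow it. Its edges are the legal words $\ta W\tb$.

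For long $W$, the preceding letters lie in one column of cells and are ordered along $E^s$. The following letters are ordered along $E^u$. Two edges with $\ta\ne\ta'$ and $\tb\ne\tb'$ give a proper encounter, and the sign of $q(0)$ records whether the two orders agree. We call $\Ext(W)$ \emph{monotone} if only one sign occurs. A monotone graph is a forest.

The \emph{Rauzy graph} $G_n$ has the legal words of length $n$ as vertices and those of length $n+1$ as edges. Suppose each of its edges lies on a directed cycle. This holds whenever $Z$ is a Hausdorff limit of finite unions of closed orbits. Let $r(n)$ be the number of edges minus the number of vertices. The \emph{rank} of $G_n$ is the pair
\[
\big(r(n),\ \text{number of components}\big),
\]
ordered lexicographically. We use two facts.
\begin{itemize}
\item A proper subgraph with the same cycle property has smaller rank. Indeed, $r$ is the sum of the numbers $(\text{outdegree}-1)$, so only components that are circles can be lost without lowering $r$.
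\item Up to homotopy, $G_{n+1}$ is obtained by replacing each vertex $W$ of $G_n$ by $\Ext(W)$. If all $\Ext(W)$ are trees, this is a homotopy equivalence. If they are forests and not all trees, the rank drops.
\end{itemize}

\begin{lemma}\label{aubry}
Let $P$ be nonconstant. Let $Z$ be a Hausdorff limit of finite unions of closed orbits. Suppose its orbits have zero cost for $f_P$ and satisfy $\Theta\ge cT-C$. Then $Z$ can be coded as above, its long words have monotone extension graphs, and $Z\subset K(P)$.
\end{lemma}

\begin{proof}
By \eqref{switch} and \eqref{poly}, all long proper encounters in $Z$ have the same sign of $q(0)$. So $Z$ contains no component, and its long extension graphs are monotone. Hence $r(n)$ is bounded and $G_n$ has $O(n)$ vertices. Every legal word of length $n$ therefore lies on a cycle of length $O(n)$. The corresponding closed orbit has cost $O(ne^{-cn})$.
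\end{proof}

The lemma applies to supports of minimizing measures, so $K(P_0)$ meets both components. Since the functions $v$ are equicontinuous, it also applies to Hausdorff limits of Aubry sets.

Fix a coding near $K(P_0)$. Let $\mathcal U$ be the set of nonconstant polynomials $P$, of any degree, with $f_P$ in a small open $C^\theta$-ball about $f_{P_0}$. For $P\in\mathcal U$, the set $K(P)$ lies in the coded neighbourhood, meets both components, and is upper semicontinuous in $f_P$. The rank of its graphs $G_n$ is eventually constant, and we call it the rank of $P$.

\subsection{Minimal rank}

\begin{lemma}\label{constant}
Let $P_t\in\mathcal U$ be a continuous path of bounded degree. Suppose the extension graphs of $K(P_t)$ are forests for words longer than a fixed bound. If $P_{t_0}$ has the least rank occurring in $\mathcal U$, then $K(P_t)$ is constant near $t_0$.
\end{lemma}

\begin{proof}
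Fix a large $n$. On an interval about $t_0$, the graph $G_n$ of $K(P_t)$ is a subgraph of that of $K(P_{t_0})$. By minimality the two are equal, and all later extension graphs are trees. So the number of legal words of each length is constant on this interval. By upper semicontinuity the set of these words is locally constant, hence constant.
\end{proof}

Choose $P\in\mathcal U$ of least rank and put $K=K(P)$. Let $\eta$ be small, with the sign of the leading coefficient of $P$. By \eqref{poly} and Lemma~\ref{constant}, $K(P+\eta\Theta^k)=K$ for each $k$. So we may assume $\deg P\ge3$.

Subtracting the zero-cost identities for $P$ and $P+\eta\Theta^k$ shows that on $K$ each $b_k$ is a constant $\beta_k$ plus a $\theta$-H\"older coboundary. Extend the transfer functions to $X$, smooth them along the flow without changing them on $K$, and change the charts. Then $b=\beta$ on $K$, and $\varsigma\beta_2>0$.

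If $r(n)=0$ for large $n$, then $K$ is a finite union of closed orbits and Proposition~\ref{finite} holds. \emph{For the rest of the section we assume $r(n)>0$ and derive a contradiction.}

It is now convenient to relabel the combinations of the $b_k$. For a polynomial $Q(T)$, consider the linear form on series that takes $(Iq)'$ to $\pm Q(-\partial_\zeta)q|_{\zeta=0}$. From now on $f_Q$ denotes this form applied to $b-\beta$, so $f_Q$ vanishes on $K$. Choose the sign so that our minimal combination is $f_P$, up to a constant, for a polynomial $P$ with positive leading coefficient.

Consider an encounter with $q=\rho e^{-T\beta'}$ and $\rho$ bounded. Lemma~\ref{twist} gives, for $Q$ with bounded degree and coefficients,
\begin{equation}\label{exact}
\Delta f_Q=\pm e^{-\beta_1T}\Big(\sum_j\frac{(-1)^j}{j!}\,\partial_\zeta^j\rho(0)\,Q^{(j)}(T)+O(1)\Big).
\end{equation}

\subsection{Defects}

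A \emph{defect} of a subshift is an illegal word $\ta W\tb$ such that $\ta W$ and $W\tb$ are legal. We call $W$ its \emph{core}, and the flow time along $W$ its \emph{duration}.

\begin{lemma}\label{defectcost}
Consider an orbit segment and its defects relative to an Aubry set $K(f)$. Suppose that at each core $W$ the graph $\Ext(W)$ is connected. Suppose also that each proper encounter along $W$ has $\Delta(f-m(f))$ of the sign of $\pm q(0)$ and of size comparable to a number $d(W)$. Then, up to a bounded additive error, the cost of the segment is comparable to $\sum d(W)$.
\end{lemma}

\begin{proof}
Consecutive maximal legal subwords overlap in the cores. Choose orbits of $K(f)$ through these subwords. Switch them together one after another, discarding the second orbit each time. This gives the upper bound.

No edge can be added to a connected monotone graph without destroying monotonicity. So each defect can be switched with an orbit of $K(f)$ in a way that lowers the total cost by at least $c\,d(W)$. The later defects survive this switch. Doing so at each defect in turn gives the lower bound.
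\end{proof}

We now describe the defects of $K$. A word is \emph{left special} if at least two letters can precede it, and \emph{right special} if at least two can follow it. Long extension graphs are trees and $r(n)$ is constant. Hence the long left special words are the prefixes of finitely many infinite words $\bx$, and the long right special words are the suffixes of finitely many infinite words $\by$. We call these infinite words \emph{rays}.

Suppose a long word $W$ is a prefix of $\bx$ and a suffix of $\by$. Let $\tb_0$ be the next letter of $\bx$, and $\ta_0$ the previous letter of $\by$. Then $\ta W\tb$ is legal exactly when $\ta=\ta_0$ or $\tb=\tb_0$. Since $r(n)>0$, there are arbitrarily long such words, and hence arbitrarily long defects.

\begin{lemma}\label{spine}
Fix $D$. For every sufficiently long defect $\ta W\tb$ of $K$:
\begin{enumerate}
\item[(a)] The extension of $W$ by $D$ letters of $\by$ on the left and $D$ letters of $\bx$ on the right is legal. We call an orbit of $K$ through it the \emph{spine}.
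\item[(b)] Every orbit of $K$ through $\ta W$ follows $\bx$ for $D$ more letters, and symmetrically for $W\tb$.
\item[(c)] A subsequent long defect begins and ends at least $D$ letters later.
\end{enumerate}
\end{lemma}

\begin{proof}
There are finitely many rays. So if bounded shifts of two rays of the same kind agree on a long enough block, they are equal.

If (a) failed, the extension would contain a defect whose core contains $W$. That core would begin a ray that shifts onto $\bx$. The last letter of the defect would continue this ray, so the defect would be legal.

If (b) failed, a short extension of $\ta W$ would be right special. Its ray would be a shift of $\by$, forcing $\ta=\ta_0$.

For (c), the core of a defect beginning within $D$ letters would follow $\bx$ through the position of $\tb$. This is impossible since $\tb\neq\tb_0$. The other end is symmetric.
\end{proof}

A \emph{collision} is a long overlap of a ray $\bx$ with a ray $\by$, taken together with all overlaps whose ends are at bounded distance from its ends. Its \emph{rows} are the orbits of $K$ forward asymptotic to $\bx$. Its \emph{columns} are those backward asymptotic to $\by$. Both are synchronized with the overlap, and the spine supplies row $0$ and column $0$.

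There are finitely many rows and columns unless a ray is eventually periodic. In that case the spine is a closed orbit, and there are finitely many rows and columns modulo its period. We then call the collision \emph{periodic}.

In the limit of long overlaps, an orbit close to $K$ that runs through the collision is described by a pair $(i,j)$ of a row and a column. The pairs that occur in $K$ are $(i,0)$ and $(0,j)$. The other pairs are defects.

Let $\cs_i,\cu_j$ be the series $\cs,\cu$ of the rows and columns relative to the spine, and put $q_{ij}=\cs_i\cu_je^{-T\beta'}$. By monotonicity, the numbers $\cs_i(0)$ with $i\ne0$ have one sign, and so do the numbers $\cu_j(0)$ with $j\ne0$. Put
\[
T_{ij}=-\partial_\zeta\log q_{ij}\big|_{\zeta=0},\qquad \nu_{ij}=\partial_\zeta^2\log q_{ij}\big|_{\zeta=0}.
\]
Each is a row term plus a column term. The number $T_{ij}$ is the duration of the defect up to $O(1)$, and $\nu_{ij}$ takes finitely many values.

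\subsection{Rewarding one class of defects}

Let $R\to\infty$ run through durations of defects. Assume that for some small $\kappa>0$:
\begin{equation}\label{noperiod}
\text{no defect with duration in $[R-2\sqrt R,R+2\sqrt R]$ has a period at most $\kappa R$.}
\end{equation}
Each unit interval contains boundedly many durations. So we may assume that the configuration of the pairs $(T_{ij}-R,\nu_{ij})$ converges. Among the defects at bounded distance from $R$, choose one with the least value $\nu$ of $\nu_{ij}$, and replace $R$ by its $T_{ij}$.

Call a defect \emph{cheap} if $(T_{ij}-R,\nu_{ij})\to(0,\nu)$. Fix $k$, and put
\[
Q(T)=P(T)\,\frac{(T-R)^2-\nu-\eps}{R^2}+\eta T^k\quad(0\le\eta\le R^{-k}),\qquad \omega=\frac{P(R)}{R^2}e^{-\beta_1R}.
\]
The coefficients of $Q$ tend to those of $P$. Hence, for any fixed length and large $R$, the words of that length in $K(Q)$ are legal in $K$. Put $\delta=-m(f_Q)\ge0$.

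\begin{prop}\label{reward}
There is $\eps_0>0$ such that, for fixed $\eps\in(0,\eps_0]$ and large $R$:
\begin{enumerate}
\item[(a)] $\delta\asymp\eps\omega/R$, with constants independent of $\eps$. The set $K^*=K(Q)$ contains no defect of $K$ shorter than $R-O(1)$.
\item[(b)] $K^*$ has minimal rank. It is independent of $\eta$, and of $\eps$ in any fixed compact subinterval. For $n\gg R$ and $1\ll n'\ll R$, the map $G_n(K^*)\to G_{n'}(K)$ is a homotopy equivalence. At each collision of duration $R+O(1)$ treated in Step 2 below, the spine remains legal in $K^*$.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{exact} there is $L_0$ with the following property. Along long words legal in $K$ with $|T-R|\ge L_0$, every proper encounter has $\Delta f_Q$ comparable to $\pm q(0)Q(T)$, and $Q(T)>0$.

Now consider a collision of duration $R+O(1)$. By \eqref{add} and \eqref{exact}, switching $(i,j)$ with $(i',j')$ changes $\int f_Q$ by
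\begin{equation}\label{monge}
\omega\big(\phi_{ij'}+\phi_{i'j}-\phi_{ij}-\phi_{i'j'}+o(1)\big).
\end{equation}
Here $\phi_{i0}=\phi_{0j}=0$, and
\[
\phi_{ij}=\lim|q_{ij}(0)|e^{\beta_1R}\big((T_{ij}-R)^2+\nu_{ij}-\nu-\eps\big).
\]
The term $O(1)$ in \eqref{exact} and the term $\eta T^k$ do not contribute, because $\deg P\ge3$.

Increase $L_0$ so that cheap defects have $|T-R|<L_0$. Fix $L_1\gg L_0$, much larger than the extent or the period of any collision that meets this range.

\smallskip
\emph{Step 1: the only short defects are cheap.} First take a small fixed $\eps<0$. We claim that $K(Q)=K$. Move along the segment from $P$ to $Q$. The condition that the Aubry set contains $K$ is closed. If it contains $K$, it contains no defect, because switching a defect with its spine would lower the cost. So it equals $K$, and Lemma~\ref{constant} shows that the condition is also open. Thus $\delta=0$.

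Next suppose that $K(Q)$ contains a defect of duration at most $R+L_1$ that is not cheap. For $|\eps|$ small, switching it with the spine gains at least $c\,\omega$. Any stretch of the spine of length $O(R)$ lies on a cycle of length $O(R)$ in $G_n(K)$, where $n$ is a large multiple of $R$. So its cost is at most $CR\delta+o(\omega)$. By \eqref{switch}, $R\delta\ge c_1\omega$ for a constant $c_1>0$.

So, as long as $R\delta<c_1\omega$, only cheap defects occur up to duration $R+L_1$. In that range we bound the right derivative of $\delta$ in $\eps$. It equals $R^{-2}\int f_P\,d\mu$ for a measure $\mu$ minimizing $f_Q$. By \eqref{noperiod}, each defect of duration at most $R+\sqrt R$ has frequency $O(1/R)$. Lemma~\ref{defectcost}, applied to $f_P$, gives
\[
\int f_P\,d\mu\le CP(R)e^{-\beta_1R}/R .
\]
So the derivative is at most $C\omega/R$. Integrate from $-\eps$ to $\eps$. For small $\eps_0$ the condition $R\delta<c_1\omega$ persists, and $\delta\le C\eps\omega/R$.

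Conversely, let $(i,j)$ be cheap. Switching two cycles as above, through $(i,0)$ and $(0,j)$, gives a closed orbit of length $O(R)$ with $\int f_Q\le-c\,\eps\omega$. This proves (a).

\smallskip
\emph{Step 2: the rank does not increase.} On $K^*$ we have $b-\beta=O(e^{-cR})$. So the sign rule for $|T-R|\ge L_0$ holds for all long words of $K^*$: use \eqref{exact} for $T\le2R$ and Lemma~\ref{twist} beyond. These words have monotone extension graphs.

Every other long word that is both left and right special in $K^*$ belongs to a collision. This is because its long prefixes and suffixes are special in $K$.

We perform together the replacements $W\mapsto\Ext(W)$ for the words of one collision. In the periodic case we stop at duration $R+L_1/2$. Before these replacements, the collision occupies a tree in the Rauzy graph, or a circle with trees attached if it is periodic. Afterwards it occupies the following graph $\mathcal G$.
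\begin{itemize}
\item The nonzero rows and columns are vertices, taken modulo the period in the periodic case.
\item Each cheap pair that occurs in $K^*$ is an edge.
\item The spine is the edge $(0,0)$, or a circle in the periodic case, if it is legal in $K^*$.
\item A row $i$ is \emph{attached} to the spine if $K^*$ contains $(i,l)$, where $l=0$ or the duration of $(i,l)$ exceeds $R+L_1$. The same applies to columns.
\end{itemize}

Since $T_{ij}$ and $\nu_{ij}$ are sums of row and column terms, the cheap pairs form disjoint complete bipartite blocks. In the periodic case, choose representatives so that each block has this form. Put $s_i=|\cs_i(0)|$ and $u_j=|\cu_j(0)|$. Within a block, $\phi_{ij}=-c\,\eps s_iu_j$. For any fixed column $l$, the ratio $\phi_{il}/s_i$ is the same for all rows of the block.

For pairs that occur in $K^*$, the expression \eqref{monge} is nonnegative in the limit. This has three consequences.
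\begin{itemize}
\item Edges $(i,j)$ and $(i',j')$ of a block satisfy $(s_i-s_{i'})(u_j-u_{j'})\ge0$. So the edges of a block form a forest.
\item Suppose $i$ is attached through $(i,l)$, and $(i',j)$ is an edge of its block. Since $\phi_{il}\ge0$, we get $s_i\le s_{i'}$. So at most one row carrying an edge is attached. The same holds for columns.
\item A row $i$ and a column $j$ of one block are not both attached. Otherwise $\phi_{il}+\phi_{l'j}\le\phi_{ij}+\phi_{l'l}$. But $\phi_{ij}<0$, and $\phi_{l'l}\le\phi_{il}$ because the pair $(l',l)$ is longer still.
\end{itemize}
Hence $\mathcal G$ has no cycle other than the circle of a periodic spine. The rank therefore does not increase, and it drops unless $\mathcal G$ is connected and contains the spine.

By minimality the rank never drops, here or at any other word. Lemma~\ref{constant} gives the independence of $\eps$ and $\eta$. This proves (b).
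\end{proof}

We finish in two cases, according to the lengths of cycles in the components of $G_n(K)$ that are not circles.

\subsection{Short cycles}

Suppose that, for a sequence $n\to\infty$, such a component contains a simple cycle $\alpha$ of length $p=o(n)$. It passes through a left special vertex and a right special vertex. So collisions occur along $\alpha$ in every period, up to length $n$.

Choose $R$ with $p\ll R\ll n$ so that each ray follows the periodic word of $\alpha$ either for a time $o(R)$ or for a time much longer than $R$. Then $\alpha$ is the spine of every collision near duration $R$ that it meets.

We can also arrange \eqref{noperiod}. Indeed, consider a defect with a short period and with duration in $[R/2,2R]$. By the Fine--Wilf theorem, its ray determines the periodic word. The defect is the shortest illegal prefix of that word. So there are boundedly many such defects to avoid.

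By Proposition~\ref{reward}(b), the defects of $\alpha$ relative to $K^*$ lie beyond the collisions of Step 2. Their cores have connected extension graphs and $T\ge R+L_0$. Apply Lemma~\ref{defectcost} to $f_Q$ and many turns of $\alpha$, with $d(W)=|q(0)|Q(T)$. The set $K^*$ does not depend on $\eps$, and $d(W)$ depends on $\eps$ only by a bounded factor. So the costs of $\alpha$ for $\eps=\eps_0$ and for $\eps=\eps_1$ are comparable, with constants independent of $\eps_1$.

However, $\alpha$ is a cycle of $G_n(K)$, so its cost per unit time is
\[
\delta+O(e^{-cn})\asymp\eps\omega/R .
\]
For small $\eps_1$ this is a contradiction.

\subsection{Long cycles}\label{long}

It remains to treat the case where all these cycles have length at least $cn$. Then \eqref{noperiod} holds automatically and no ray is eventually periodic. So $K$ has finitely many asymptotic pairs up to shift. Take their Hamiltonians as the list of Section~\ref{S4}. Let $m_0$ be the square of the length of this list, and put $\Lambda=(m_0+1)\beta_1$.

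Let $L$ be large. Consider the simple directed cycles $\gamma$ of $G_n(K^*)$, with $n=\lceil LR\rceil$, in components that are not circles. There are boundedly many of them, and their lengths are comparable to $R$.

\smallskip
\emph{Their normal forms are proportional.} Each $\gamma$ has cost $O(Re^{-cLR})$, both for $\eta=0$ and for $\eta=R^{-k}$. Subtracting, for each $k$, shows that there is a series $\beta^*$ with
\begin{equation}\label{prop}
B(\gamma)=\ell(\gamma)\beta^*+O(R^Ce^{-cLR})\qquad\text{for all these }\gamma .
\end{equation}
Let $T$ be the least duration of a defect of $K$ in these cycles. The lower bound on $\delta$ shows that $K^*$ contains a defect of length $O(R)$. So $T\asymp R$, with constants independent of $L$. For large $L$, the error in \eqref{prop} is negligible.

\smallskip
\emph{They are tame.} Follow orbits of $K$ through the maximal legal subwords of $\gamma$, and jump at the midpoints of the cores. Left special words recur with gaps at least $cR$, so there are boundedly many jumps. Condition (a) of tameness is Lemma~\ref{spine}(c). Condition (b) holds with $H_j=0$.

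For condition (c), let two orbits of $K$ share a word $W$ of length comparable to $R$. Since $\Ext(W)$ is connected, they are joined by a chain in $K$ in which neighbours share $W$ and one more letter. Iterate this and use compactness. For any $L'$ we obtain a chain in which each pair of neighbours does one of three things:
\begin{itemize}
\item they agree from the start of $W$ onwards;
\item they agree up to the end of $W$;
\item they agree for $L'R$ letters beyond both ends of $W$.
\end{itemize}
The word $W$ has boundedly many extensions of that length, so the chain can be taken of bounded length. By Lemma~\ref{asym}, the three kinds of link give a stable shear, an unstable shear and a negligible error, up to small time shifts.

At a defect, Lemma~\ref{spine}(a),(b) lets us pass to the spine by one stable shear and leave it by one unstable shear. All remaining links can be taken inside the core extended by $D\to\infty$ letters on both sides. This gives condition (c).

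\smallskip
\emph{Their lengths are nearly commensurable.} Two rays cannot overlap in two ways at bounded distance, since that would give a short cycle. So the $A_j$ take at most $m_0$ nonzero values. Apply Corollary~\ref{cancel} to \eqref{prop}, with $\lambda=\ell(\tilde\gamma)/R$ and $\tilde\lambda=\ell(\gamma)/R$, and invert the Vandermonde matrix.

It follows that, for each $A\neq0$, the number of passages of $\gamma$ with $A_j=A$ is asymptotically proportional to $\ell(\gamma)$. Some such $A$ occurs. So there is $a>0$ with
\[
\ell(\gamma)\in aR\,\mathbb Z+o(R)\qquad\text{for all these }\gamma .
\]
Now let $n'=\lceil a'R\rceil$ with $a'>0$ small. A simple cycle $\alpha$ of $G_{n'}(K)$, in a component that is not a circle, has
\[
ca'R\le\ell(\alpha)\le Ca'R .
\]
By Proposition~\ref{reward}(b), $\alpha$ is homologous to an integer combination of the cycles $\gamma$. The coefficients are bounded, because each $\gamma$ crosses each of the boundedly many branches of $G_{n'}(K)$ boundedly often. Length is additive on this homology up to $O(Re^{-cn'})$. Hence $\ell(\alpha)\in aR\,\mathbb Z+o(R)$. This is impossible when $Ca'<a$.

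Proposition~\ref{finite} is proved.\qed

\section{Recovery of an unstable arc}\label{S6}

Let $f$, $K$ and $\beta$ be as in Proposition~\ref{finite}.

\begin{lemma}\label{filter}
Closed orbits of bounded cost spend bounded time outside any given neighbourhood of $K$.
\end{lemma}

\begin{proof}
By the definition of $K$, closed orbits that leave a smaller neighbourhood cost at least some $\eps>0$. Cover the complement of the given neighbourhood by finitely many tiny balls. By the closing lemma, each return of an orbit to one of these balls costs at least $\eps/2$.
\end{proof}

So a sequence of closed orbits outside $K$, with bounded cost and growing length, shadows a fixed cyclic chain of heteroclinic orbits. These are joined by passages along $K$ whose durations tend to infinity. Here heteroclinic includes homoclinic.

Choose a base point on each orbit of $K$. On a heteroclinic orbit $w$ from the orbit of $o$ to that of $o'$, mark points $w^-\in W^{uu}(o)$ and $w^+\in W^{ss}(o')$ in fixed fundamental domains. Put
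\[
\cu_w=\cu(o,w^-),\qquad \cs_w=\cs(o',w^+),\qquad J_w=\int_{w^-}^{w^+}b_1 .
\]
Then $|\cu_w(0)|\asymp|\cs_w(0)|\asymp1$, uniformly in $w$. By transversality, only finitely many $w$ have $J_w$ below a given bound.

By Lemma~\ref{asym}, the jump in a passage of duration $T_j$ from $w$ to $\tilde w$ consists of two principal shears, with
\[
q_j=-\cs_w\cu_{\tilde w}e^{-T_j\beta'} .
\]
The factors of weight zero in Lemma~\ref{asym} are absorbed into the adjacent segments. This makes $H_j$ the full integral of $b-\beta$ along the heteroclinic orbit.

Write $\cu(z,\tilde z)=x+h_z(x)I+\cdots$, where $x$ is the affine parameter of $\tilde z\in W^{uu}(z)$. Define the \emph{slope}
\[
\Sigma(x,x')=\frac{h_z(x')-h_z(x)}{x'-x}.
\]

\begin{prop}\label{arc}
For a suitable choice of normal charts, there is an affine map from an unstable arc in $SM_1$ onto one in $SM_2$ that changes $\Sigma$ by a constant.
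\end{prop}

\begin{proof}
Let $\alpha\subset K\cap SM_1$ be a closed orbit with base point $o$. Fix an orbit $w_0$ homoclinic to $\alpha$, and let $w$ be any other. Let $\gamma$ shadow the cyclic chain $(w_0,w_0,w)$. Its passages have durations $T_1$ (from $w_0$ to $w_0$), $T_2$ (from $w_0$ to $w$) and $T_3$. Choose them with
\[
T_2-T_1\to\infty,\qquad T_3-T_2\to\infty,\qquad T_3/T_1\to1 .
\]
By hypothesis there is $\tilde\gamma\subset SM_2$ with $B(\tilde\gamma)=B(\gamma)$. It has the same bounded cost, so it lies in $K$ or shadows a fixed chain. Let $T$ be the shortest duration of a passage in the two orbits, and take $\Lambda=3\beta_1$.

First we show that $T=T_1+O(1)$. Shorten every passage longer than $LT$ to about $LT$, where $L$ is large. This changes $B$ negligibly modulo $\R\beta$, and makes both sequences tame. If $T_1-T\to\infty$, then all $A_j$ vanish. Corollary~\ref{cancel} with $m=2$ would then give $\sum\tilde A_j^2=0$, which is false.

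Since $\ell(\tilde\gamma)=\ell(\gamma)$, no shortening is needed. The cluster of exponents $T_j+O(1)$ contributes $(Iq_j)'$ to $B(\gamma)$. By \eqref{exponent}, terms of $B(\tilde\gamma)$ in this cluster come only from passages of duration $T_j+O(1)$. So $\tilde\gamma$ has such a passage for each $j=1,2,3$. Equality of lengths leaves room for no others. Therefore $q_j-\tilde q_j$ is negligible. In particular, $\tilde T_j-T_j$ converges to a limit that is bounded independently of $w$.

Passages $1$ and $2$ of $\tilde\gamma$ are joined by a heteroclinic orbit $v$. Compare the clusters at $T_1+T_2$, using Proposition~\ref{expand}(ii). Their constant terms are comparable to
\[
e^{-\beta_1(T_1+T_2)-J_{w_0}}\qquad\text{and}\qquad e^{-\beta_1(T_1+T_2)-J_v},
\]
with constants independent of $w$. Hence $v$ lies in a finite set independent of $w$.

Now compare $q_2$ with $\tilde q_2$. We may choose $T_2$ tending to zero modulo each period of $K$. Then $\lim(\tilde T_2-T_2)$ is a multiple of the period of the orbit along which that passage runs. Let $o'$ be the base point of that orbit. By \eqref{add}, for some point $z$ of the appropriate leaf,
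\[
\cs_{w_0}\cu_w=\cs_v\,\cu(o',z)\qquad\text{or}\qquad \cs_{w_0}\cu_w=\cu_v\,\cs(o',z).
\]
The points $w^-$ are dense in the fundamental domain of $W^{uu}(o)$. The right-hand sides range over finitely many curves in $\R[[I]]$, each a continuous graph over its constant term. By Baire's theorem, on some arc $\cu(o,\cdot)$ is a constant series times $\cu(o',\cdot)$ or $\cs(o',\cdot)$.

Reversing unit vectors in $SM_2$ and exchanging $x$ with $y$ gives another family of normal charts, in which $\cs$ and $\cu$ are exchanged up to sign. So we may assume the first alternative. The coefficients of $I^0$ and $I^1$ give the proposition.
\end{proof}

\section{From an arc to a common cover}\label{S7}

Let $\Gamma_i=\pi_1(M_i)$, and let $\partial_i$ be the boundary circle of the universal cover. The geodesics issuing from $\xi\in\partial_i$ form a line $\partial_i\setminus\{\xi\}$. By \eqref{add}, this line carries an affine structure and a slope $\Sigma$ defined up to an additive constant. By (R4), the affine parameters are $C^1$ charts of $\partial_i$ that depend continuously on $\xi$.

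Let $t$ be the time at which the unstable distance between the points with parameters $x,x'$ reaches $1$. Then \eqref{add} gives, locally uniformly,
\[
\Sigma(x,x')=-2\int_0^tb_2+O(1).
\]
This has two consequences. First, changing $\xi$ changes $\Sigma$ by a locally bounded amount. Second, since $\beta_2\neq0$ and the stable leaves of $K$ are dense, $\Sigma$ is unbounded on every arc.

Call a $C^1$ diffeomorphism between arcs \emph{admissible} if it changes $\Sigma$ by a locally bounded amount.

\begin{lemma}\label{discrete}
There are no $C^1$ maps $\Phi_n$, and points $x_n$ in a compact part of a line, with the following properties. The numbers $\tau_n=\Phi_n(x_n)-x_n$ are nonzero and tend to zero. On the interval $|x-x_n|\le|\tau_n|^{1/2}$, we have $\Phi_n'\to1$ uniformly and $\Phi_n$ changes $\Sigma$ by at most a constant $C$.
\end{lemma}

\begin{proof}
Flow until $\tau_n$ has size $1$, and take a limit modulo the deck group. This gives a line and a nonzero translation of it that changes $\Sigma$ by at most $C$. The set of all such pairs (line, $\pm$translation) is closed and invariant under the deck group.

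Assign to each unit vector its line and the translation given by its unit unstable Jacobi field. Let $U>0$ be the logarithmic derivative of unstable Jacobi fields; it is $C^1$ by (R4). The vectors giving one pair form a strong unstable leaf for the geodesic vector field divided by $U$. This flow is not a suspension, so the leaf is dense by (R5). Hence every translation of every line changes $\Sigma$ by at most $C$.

The slope over an interval is the average of the slopes over its equal subintervals. So $\Sigma$ is bounded on bounded arcs, a contradiction.
\end{proof}

At a non-isolated fixed point, an admissible map has derivative $1$. By the lemma it is then the identity nearby. Therefore:
\begin{equation}\label{unique}
\parbox{0.8\textwidth}{two admissible maps of an open arc that agree on a set with an accumulation point in the arc are equal.}
\end{equation}

\begin{prop}\label{conj}
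There is a $C^1$ diffeomorphism $\Psi\colon\partial_1\to\partial_2$ that conjugates a subgroup of finite index in $\Gamma_1$ onto one in $\Gamma_2$.
\end{prop}

\begin{proof}
Let $\mathcal Z$ be the set of pairs $(\xi,\Psi)$ such that $\Psi\colon\partial_1\to\partial_2$ is a homeomorphism, maps $\partial_1\setminus\{\xi\}$ affinely onto $\partial_2\setminus\{\Psi\xi\}$, and changes $\Sigma$ there by a constant.

Magnify the map of Proposition~\ref{arc} by the two flows, keeping its linear coefficient of size $1$, and take a limit modulo the deck groups. This shows that $\mathcal Z\ne\emptyset$. The same normalization shows that $\mathcal Z$ is compact modulo $\Gamma_2$. The set of first coordinates $\xi$ is thus closed and $\Gamma_1$-invariant, so it is all of $\partial_1$.

Suppose $(\xi_n,\Psi_n)\to(\xi,\Psi)$ in $\mathcal Z$. On a compact arc avoiding $\xi$, the maps $\Psi^{-1}\Psi_n$ tend to the identity in $C^1$ and change $\Sigma$ by a bounded amount. By Lemma~\ref{discrete}, $\Psi_n=\Psi$ on a fixed arc for large $n$.

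By \eqref{unique}, we can therefore cover $\mathcal Z$, modulo $\Gamma_2$, by finitely many pieces with the following property. In each piece the points $\xi$ lie in a short arc, and any two maps agree outside the open interval between their points $\xi$.

Some piece contains uncountably many $\xi$. Choose $(\xi_1,\Psi_1)$ and $(\xi_2,\Psi_2)$ in it so that these points accumulate strictly between $\xi_1$ and $\xi_2$. For each $(\xi,\Psi_\xi)$ in the piece with $\xi$ between them,
\[
\Psi_1(\xi)=\Psi_\xi(\xi)=\Psi_2(\xi).
\]
By \eqref{unique}, $\Psi_1=\Psi_2$. This map $\Psi$ is admissible on the whole circle.

By \eqref{unique} again, each piece contains at most one map that is admissible on the whole circle. So the maps $\Psi g$, $g\in\Gamma_1$, form finitely many classes modulo $\Gamma_2$. The stabilizer of the class of $\Psi$ has finite index in $\Gamma_1$, and $\Psi$ conjugates it into $\Gamma_2$. The image is a closed surface group, so it has finite index.
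\end{proof}

\section{Proofs of the main theorems}\label{S8}

\begin{proof}[Proof of Theorem~\ref{C}]
Apply Proposition~\ref{finite} with $M_1=M_2$, and put $F(\gamma)=\int_\gamma(f-m(f))$. Closed orbits outside $K(f)$ leave a fixed neighbourhood of it. By the definition of $K(f)$, their costs are bounded below.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Pass to the finite covers given by Proposition~\ref{conj}. The Liouville currents have positive continuous densities in the $C^1$ boundary coordinates. Since the geodesic flow is transitive, $\Psi\times\Psi$ takes one current to a constant multiple of the other.

Lengths are intersection numbers with the Liouville current \cite{Ot}. So the marked length spectra of the covers are proportional, and by (R3) the covers are homothetic. The positive number $\inf B_1/B_0$ is the same for both surfaces. It is unchanged by finite covers and scales inversely with length. So the homothety is an isometry.

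Let $G$ be the isometry group of the common universal cover. By (R6) it is discrete, and it is cocompact, hence finitely generated. The genus of $M_2$ determines the index of $\Gamma_2$ in $G$. There are finitely many subgroups of that index.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
By (R1), $\mathcal B(M_1)=\mathcal B(M_2)$. By (R6), the curvature is not constant. So $\Gamma_1$ and $\Gamma_2$ have finite index in the group $G$ above. It suffices to show that a subgroup $\Gamma$ whose quotient surface has simple length spectrum equals $G$.

Let $g\in G$. It maps each axis of $\Gamma$ to an axis with commensurable translation length. By simplicity, both axes project to the same unoriented closed geodesic.

Choose distinct unoriented primitive closed geodesics $\alpha_1,\alpha_2$, and orient them. Choose a heteroclinic geodesic $w$ from $\alpha_1$ to $\alpha_2$, and another, $w'$, leading back. Approximate this loop by closed geodesics. In the limit we see that $g$ maps a lift $\tilde w$ of $w$ to a lift of $w$ or of $w'$. Since $w'$ can be varied, it is a lift of $w$. After composing $g$ with an element of $\Gamma$, we may assume $g\tilde w=\tilde w$.

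The two ends of $\tilde w$ belong to axes with incommensurable translation lengths, so $g$ cannot exchange them. By discreteness, $g$ preserves both axes and fixes their four endpoints. A nontrivial element of $G$ fixes at most two boundary points. Hence $g=1$, and $\Gamma_1=G=\Gamma_2$.
\end{proof}

\end{document}
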